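\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathbb H}
\newcommand\Qbar{\overline{\Q}}
\newcommand\B{\mathcal B}
\newcommand\Bhat{\widehat{\B}}
\newcommand\F{\mathcal F}
\newcommand\OO{\mathcal O}
\newcommand\GG{\mathbf G}
\newcommand\gv{\mathbf g}
\newcommand\vol{\operatorname{vol}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
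\renewcommand\Im{\operatorname{Im}}
\newcommand\tiles{\rightsquigarrow}
\newcommand\pl{(\log N)^C}
\let\<\langle
\let\>\rangle

\begin{document}

\title{Algebraic Kleinian Groups and\\the Bloch Invariants of Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a torsion free geometrically finite subgroup of~$PSL(2,\C)$ is contained in a lattice if and only if it is conjugate into~$PSL(2,\Qbar)$. By the same construction, a nonzero element of the Bloch group of~$\Qbar$ has a positive multiple that is the Bloch invariant of a closed hyperbolic $3$-manifold if and only if its volume exceeds that of all its other Galois conjugates.
\end{abstract}

\maketitle

\section*{Introduction}
A closed hyperbolic $3$-manifold~$M$ with a lift of its holonomy to~$SL(2,\C)$ has a fundamental class in~$H_3(SL(2,\C^\delta))$. Goette and Zickert~\cite{GZ} identified this group with the extended Bloch group~$\Bhat(\C)$ of Neumann~\cite{N1}, and they expressed the full Cheeger-Chern-Simons class by a dilogarithm. Modulo torsion, the fundamental class is the Bloch invariant~$\beta(M)\in\B(\C)$ of~\cite{NY}. These results lead from manifolds to algebraic data. One would like to know which algebraic data come from manifolds.

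Rigidity gives two necessary conditions. First, every lattice in~$PSL(2,\C)$ is conjugate into~$PSL(2,\Qbar)$. The same then holds for all its subgroups, and~$\beta(M)$ lies in~$\B(\Qbar)$. Second, among all representations of~$\pi_1M$ in~$PSL(2,\C)$, only the holonomy has maximal volume. This implies that~$\xi=\beta(M)$ is \emph{dominant}, by which we mean that~$\xi\ne0$ and
$$\vol(\sigma\xi)<\vol(\xi)\qquad\text{for all }\sigma\in\operatorname{Gal}(\Qbar/\Q)\text{ with }\sigma\xi\ne\xi\;.$$

In the converse direction, Brooks~\cite{Br} proved that a geometrically finite group becomes a subgroup of a lattice after an arbitrarily small deformation. Fujii and Soma~\cite{FS} showed that totally geodesic boundaries are dense in moduli space. These results do not apply to a group or a surface that is given exactly. Neumann~\cite{N2} records the restriction on the conjugate volumes, and he points out that no method is known to produce manifolds with a given Bloch invariant.

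We prove that both conditions are sufficient. By Theorem~\ref{LatticeThm}, every torsion free geometrically finite subgroup of~$PSL(2,\Qbar)$ is contained in a lattice. It follows that a closed hyperbolic surface embeds as a totally geodesic surface in a closed hyperbolic $3$-manifold if and only if its traces are algebraic. By Theorem~\ref{BlochThm}, every dominant element of~$\B(\Qbar)$ has a positive multiple of the form~$\beta(M)$ with~$M$ closed and connected. This determines the fundamental classes of closed hyperbolic $3$-manifolds in~$\Bhat(\C)$ up to positive multiples.

Our manifolds are Dehn fillings of unions of the blocks of Costantino and D.~Thurston, see~\cite{CT}, \cite{Co}. We describe these blocks by Gram matrices, compare~\cite{WY}, and take their holonomy in a dense $S$-arithmetic subgroup of~$SL(2,\C)$. Many copies of a manifold with boundary can be extended at random and glued to each other so that very little boundary is left. This boundary can be reduced to a fixed finite list of surfaces, and linear algebra then removes it altogether. The idea of gluing equidistributed pieces and correcting the error afterwards comes from Kahn and Markovic~\cite{KM1}, \cite{KM2}, see also Bowen~\cite{Bw}. The use of reflections in circles is due to Brooks.

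Section~\ref{TilingSect} introduces tilings, and Section~\ref{FillSect} shows how to fill their holes. In Section~\ref{ArithSect} we reduce arithmetic holes to a finite list. Section~\ref{RandomSect} constructs the random pieces that are glued in Section~\ref{CloseSect}. The main results are proved in Section~\ref{MainSect}, and Section~\ref{MoreSect} collects some consequences.

\begin{rem}
All manifolds and surfaces are oriented. The letter~$C$ denotes constants that may change from line to line.
\end{rem}

\section{Tilings}\label{TilingSect}
Put~$G_0=SL(2,\C)$ and~$\<g,h\>=\frac12\tr(gh^{-1})$. This is the bilinear form associated with the determinant, and~$G_0\times G_0$ acts by~$(a,b)g=agb^{-1}$ as its special orthogonal group. Hence a triple with nondegenerate Gram matrix is determined by this matrix up to a unique rotation. A quadruple is determined by its Gram matrix and the sign of its determinant.

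The image of the upper half plane under~$\delta\in G_0$ is a disc. The reflection in its boundary is complex conjugation followed by~$g=\delta\bar\delta^{-1}$, and the product of two reflections is~$g_1g_2^{-1}$. If two disjoint discs span planes at distance~$l$, then~$\<g_1,g_2\>=-\cosh l$. Four mutually tangent discs in a fixed order give the \emph{standard quadruple}. Their planes contain four alternate faces of a regular ideal octahedron. The double of the octahedron along these faces is the \emph{block}. It has six annular cusps, its boundary consists of four thrice punctured spheres, and its group is generated by the~$g_ig_j^{-1}$.

Fix a large number~$n_0$. An \emph{edge} is a pair in~$G_0$ with
$$\<g_1,g_2\>=-\cosh l\;,\qquad z=2\pi/l\;,\qquad\Re z\ge\max(n_0,|\Im z|)\;.$$
We call~$l$ its \emph{length} and~$z$ its \emph{circumference}. A \emph{triangle} is a triple whose pairs are edges. A quadruple whose pairs are edges can be moved close to the standard quadruple or close to its inverse. In the first case we call it a \emph{tetrahedron}. Any six lengths occur.

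Let~$D_{123}\approx-4$ be the Gram determinant of a triangle. The \emph{foot} of~$g_3$ is its projection to~$\{g_1,g_2\}^\perp$ multiplied by~$\sinh l/\sqrt{-D_{123}}$. This is a unit vector. In a tetrahedron with Gram determinant~$D\approx-16$, the angle~$\theta$ between the feet of~$g_3$ and~$g_4$ is small and satisfies
$$\sin^2\theta=-\frac{D\,\sinh^2l}{D_{123}D_{124}}\;.$$
Let~$R_\theta$ be the rotation by~$\theta\in\C$ that fixes~$g_1$ and~$g_2$, directed so that~$\theta\approx l$ for tetrahedra. Then~$t=\theta/l$ is a holomorphic function of the six squared lengths. It is real for real arguments, and
\begin{equation}\label{WidthEq}
t=1-\frac{l_{12}^2}{24}-\frac{l_{13}^2+l_{14}^2+l_{23}^2+l_{24}^2}8+\frac{l_{34}^2}8+O\bigl(\max|l_{ij}|^4\bigr)\;.
\end{equation}

A \emph{wedge} of \emph{width}~$w$ is a pair of triangles~$(g_1,g_2,g_3)$, $(g_1,g_2,g_4)$ such that~$R_{lw}$ maps the first foot to the second. The \emph{twist}~$\tau=(g_1g_2^{-1},g_2^{-1}g_1)$ equals~$R_{\pm2il}$. Applying it to one of the triangles changes~$w$ by~$\pm2i$.

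\begin{Definition}
A \emph{surface} is a finite set of abstract oriented triangles whose sides are glued in pairs, reversing orientation. Each of the resulting edges carries a length as above and a width~$w\in\C/2i\Z$ with~$0<\Re w\le\Re z$. The \emph{mirror}~$\Sigma^*$ of~$\Sigma$ has the opposite orientation and the same lengths and widths.

A \emph{tiling} of a surface~$\Sigma$ consists of finitely many surfaces, the \emph{tiles}, and length preserving identifications. Each triangle of~$\Sigma$ is identified with its own triangle of a tile, preserving orientation. The other triangles of the tiles are identified in pairs, reversing orientation. The edges of the tiles then line up in paths and cycles. Each path must join the two sides of an edge of~$\Sigma$ and have the same total width. Each cycle must have total width~$z$ modulo~$2i\Z$.
\end{Definition}

A tetrahedron is a surface with the widths~\eqref{WidthEq}. A \emph{geodesic tile} is a hyperbolic manifold of finite volume that is bounded by totally geodesic pairs of pants. We require that these meet with matching seams along geodesics of length~$2l$ and at angles~$lw$, so that they define a surface. We allow one fixed geodesic tile and its mirror. These and the tetrahedra are the \emph{solid} tiles. The other tiles are called \emph{holes}.

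We form combinations of surfaces with nonnegative rational coefficients. We write~$\Sigma\tiles\Sigma'$ if for some~$n\ge1$ there is a tiling of~$n\Sigma$ by~$n\Sigma'$ and solid tiles. When we count tiles, we divide by~$n$.

\begin{Lemma}\label{CancelLemma}
If~$\Sigma+\Theta\tiles\Sigma'+\Theta$, then~$\Sigma\tiles\Sigma'$ with the same solid tiles. In particular, the relation~$\tiles$ is transitive.
\end{Lemma}

\begin{proof}
Identify the two copies of~$\Theta$ and compose the identifications of triangles. This replaces each edge of the tile~$\Theta$ by its path, repeatedly if necessary. If an edge reappears in its own expansion, then all paths involved consist of a single edge of~$\Theta$, because widths have positive real parts. Such edges can be dropped.
\end{proof}

\begin{Proposition}\label{GeomProp}
A tiling of the empty surface by solid tiles defines a complete hyperbolic $3$-manifold of finite volume. It contains the geodesic tiles and has no cusps other than theirs. The rest is made of eight ideal simplices for each tetrahedron.
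\end{Proposition}

\begin{proof}
Divide the block into eight ideal simplices. A tetrahedron gives a representation of the group of the block close to the standard one. Order the two ends of the edges in each cycle consistently, and move the corresponding ideal vertex to the attracting fixed point of~$g_1g_2^{-1}$. For large~$n_0$ the simplices stay positively oriented. Each pair of pants in the boundary consists of two ideal triangles and depends only on the corresponding triangle of the tile. The same holds for a geodesic tile with its corner geodesics removed. So the tiles can be glued isometrically. Around each edge of the simplices the holonomy is trivial and the angle sum is close to~$2\pi$, hence equal to~$2\pi$. We obtain a hyperbolic structure with one toral end for each cycle.

Develop such an end so that the chosen fixed point is~$\infty$ and the other one is~$0$. Each tile contributes an annulus in~$\C^\times$ whose core has logarithmic holonomy~$\pm2l$. On the boundary curve belonging to a triangle~$F$, mark the chosen fixed point of~$g_1g_3^{-1}$. It equals~$\varphi(F)\zeta$, where~$\zeta$ is a coordinate for the foot that~$R_\theta$ multiplies by~$e^{\pm i\theta}$, and~$\varphi(F)$ is invariant under rotations. In a tetrahedron the two marked points have ratio~$1+O(l)$. Any two triangles of the cycle are isometric to two faces of some tetrahedron. So all~$\varphi(F)$ have ratios close to~$1$, and their logarithms cancel around the cycle. Thus a curve that crosses each annulus once has logarithmic holonomy
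$$\pm il\sum w\;\in\;\pm2\pi i+2l\,\Z\;.$$
Some primitive class on the torus therefore has holonomy~$2\pi i$. By~\cite[Chapter~4]{Th}, the completion is a manifold.
\end{proof}

\section{Filling Holes}\label{FillSect}
A \emph{plain filling} of a surface is obtained as follows. On each triangle we put a tetrahedron with one new vertex. At each edge~$(g_1,g_2)$ we join the two new vertices by a \emph{chain} of tetrahedra~$(g_1,g_2,h_j,h_{j+1})$. The new edges are the \emph{spokes}~$(g_i,h_j)$ and the \emph{rims}~$(h_j,h_{j+1})$. If the widths add up correctly at the old edges, we get a tiling. Its hole consists of the triangles~$(g_i,h_j,h_{j+1})$.

In general the widths do not add up. We therefore declare some vertices~$h$ of the chains to be \emph{controls}, and we close up both spokes~$(g_1,h)$ and~$(g_2,h)$ by further chains. Controls are kept at distance at least~$4$ from each other and from the ends of their chain. Each triangle of the new hole then has exactly one vertex that is old or a control. All other vertices have valence at most~$6$.

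\begin{Lemma}\label{FillLemma}
There is a constant~$c_0$ with the following property. Let~$W\ge c_0$, and assume that~$\Re w\ge c_0\log W$ for all edges of~$\Sigma$. Then~$\Sigma$ has a filling with controls whose hole satisfies
$$z=W+O(1)\qquad\text{and}\qquad w=W+O(W^{-2})\;.$$
An edge of~$\Sigma$ of width~$w$ needs~$O(\Re w+W^{1/20})$ tetrahedra. The sum of the widths~\eqref{WidthEq} at this edge has bounded imaginary part. Each spoke of a control is closed with at most one twist.
\end{Lemma}

\begin{proof}
Call a new edge \emph{open} if it belongs to the new hole. It lies in at most five tetrahedra. Compute the sum~$t^0$ of their widths as if all open edges had length~$0$, and give the edge the circumference~$W+t^0$. By~\eqref{WidthEq} its width in the hole is~$W+O(W^{-2})$. The edges of~$\Sigma$ can now be treated separately. Fix one of length~$l$.

Give both spokes of a control the same circumference~$z'$ and chains of~$n$ tetrahedra, and put~$y=(2\pi/z')^2$. The inner tetrahedra of these chains are all congruent. So the spokes close up with~$k$ twists if
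$$z'+2ik=n\,\alpha(y)+\alpha_1(y)\;,$$
where~$\alpha=1+O(|y|+W^{-2})$ and~$\alpha_1=O(1)$ are holomorphic. For large~$m\le W$ this has a solution~$z'=n-2ik+O(1)$ that is holomorphic in the polydisc~$|n-m|$, $|k|\le m/10$. The control changes the total width at the old edge by a holomorphic function~$\gamma(y)$. By~\eqref{WidthEq}, $\gamma'(0)$ is close to~$-\frac12$. So this change is
$$f(n,k)=\gamma(0)+4\pi^2\gamma'(0)\,(n-2ik)^{-2}+O(m^{-3})\;.$$
By Cauchy's estimates, the finite differences at~$(m,0)$ satisfy
$$\Delta_n^{98}f=\delta_m\,\bigl(1+O(1/m)\bigr)\qquad\text{and}\qquad\Delta_n^{97}\Delta_kf=-2i\,\delta_m\,\bigl(1+O(1/m)\bigr)\;,$$
where~$\delta_m=99!\cdot4\pi^2\gamma'(0)\,m^{-100}$. Each of them is the difference of two sums of~$2^{97}$ values of~$f$ with~$k\in\{0,1\}$. Thus~$2^{97}$ controls form a \emph{switch} with two settings. There are four kinds of switches at the scale~$m$. They change the total width by approximately~$\pm\delta_m$ or~$\pm2i\delta_m$.

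Use the scales~$m=2^jm_0\le W^{1/20}$ for a large constant~$m_0$. Take a large constant number of switches of each kind and scale. These are~$O(\log W)$ controls with~$O(W^{1/20})$ tetrahedra. Choose the length of the main chain so that the total width differs from~$w$ by at most~$3$ modulo~$2i\Z$. The controls fit into the chain if~$c_0$ is large. If the error exceeds~$5|\delta_m|$, then one of the four kinds of switches reduces it by at least~$|\delta_m|/3$. Going through the scales, we reduce the error to~$O(W^{-5})$. By~\eqref{WidthEq} we can remove the rest by changing the squared length of one rim far from the controls by~$O(W^{-5})$. This changes its circumference by~$O(W^{-2})$.

For real~$l$, the widths away from the controls and the ends are real, and so is~$\gamma(0)$. In general their imaginary parts are~$O(|l|^2)$. There are~$O(1/|l|)$ such terms, and the terms~$f-\gamma(0)$ have a bounded sum. This bounds the imaginary part.
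\end{proof}

We fix a constant~$W_0$ that is large compared with~$c_0$. A surface is \emph{wide} if~$\Re w\ge W_0/4$ for all edges.

\section{Arithmetic Holes}\label{ArithSect}
Let~$K\subset\C$ be a non-real number field, and let~$v_0$ be the given place. Let~$S$ be a finite set of places that contains the infinite ones and at least~$100$ finite ones. We assume that~$\OO_S$ is a principal ideal domain. Put~$K_S=\prod_{v\in S}K_v$ and~$G=SL(2,K_S)=G_\infty\times G_f$, and let~$\GG$ be the special orthogonal group of the determinant over~$K_S$. The spinor norm identifies the cokernel of~$G\times G\to\GG$ with~$K_S^\times/K_S^{\times2}$.

By Dirichlet's theorem, each of these finitely many classes contains a prime element of~$\OO_S$. We choose such primes of degree one over distinct unramified rational primes, and call their product~$\mathfrak n$. Let~$\Lambda=\Gamma_0(\mathfrak n)\subset SL(2,\OO_S)$. This is a lattice in~$G$, and it is dense in~$G_0$. It is normalized by Atkin-Lehner matrices whose determinants are the chosen primes. Conjugations by these matrices and~$\Lambda\times\Lambda$ generate a lattice~$\Gamma\subset\GG$. It preserves~$\Lambda$, and
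\begin{equation}\label{SpinEq}
\GG=\Gamma\cdot(G\times G)\;.
\end{equation}
We give~$\Lambda\backslash G$ volume~$1$. The \emph{height} of a point of~$\Gamma\backslash\GG$ is the smallest norm of a representative. By reduction theory, the points of height greater than~$Q$ have measure~$O(Q^{-\delta})$ for some~$\delta>0$.

\begin{Lemma}\label{CountLemma}
Let~$B\subset G_\infty$ be a semialgebraic set of bounded complexity whose elements have norm at most~$Q$. Let~$U\subset G_f$ be a principal congruence subgroup of level at most~$Q$, let~$g\in G_f$, and let~$s\in\GG$ have height at most~$Q$. Then for some fixed~$\delta>0$,
$$\#\bigl(\Lambda\cap s(B\times UgU)\bigr)=\vol(UgU)\,\bigl(\vol B+O(Q^C\|g\|^{-\delta})\bigr)\;.$$
\end{Lemma}

\begin{proof}
This is the usual argument from mixing, see~\cite{EM}. By~\eqref{SpinEq} we may take~$s=(a,b)$ with~$a$, $b\in G$. By~\cite{GJ} and~\cite{CHH}, any $U$-invariant functions of mean zero on~$\Lambda\backslash G$ satisfy
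$$|(g\phi,\psi)|\le Q^C\|g\|^{-\delta'}\|\phi\|_2\,\|\psi\|_2\;.$$
Let~$\chi$ be the uniform probability density on the product of~$U$ and an $\varepsilon$-ball in~$G_\infty$. For~$x\in G_\infty$, the sum of~$\chi*\delta_{(x,g)}*\chi$ over~$a^{-1}\Lambda b$ is a matrix coefficient. It therefore equals~$1+O((Q/\varepsilon)^C\|g\|^{-\delta'})$. Integrate over~$x$ in sets slightly larger and slightly smaller than~$B$. Their volumes differ by~$O(Q^C\varepsilon)$. Now let~$\varepsilon$ be a small negative power of~$\|g\|$.
\end{proof}

A surface is \emph{arithmetic} if its triangles and edges can be realized by triangles and wedges in~$\Lambda$ that are compatible up to~$\Gamma$. The mirror of an arithmetic surface is realized by the inverse matrices.

To measure such a surface, let~$Z$ be the product of the symmetric spaces and trees at the places in~$S\setminus\{v_0\}$. Form a $2$-complex with one theta graph of three unit \emph{legs} for each triangle. For each edge, attach a cylinder of length~$\Re w/1000$ along the two corresponding legs on either side. An equivariant map~$f$ from the universal cover of this complex to~$Z$ consists of the following data. For each triangle we have two points~$p$, $q\in Z$ and paths from~$p$ to~$g_iq$, again called legs. For each edge we have a family of such data for its two vertices. This family joins the data of the two triangles, placed in a wedge with~$|\Im w|\le1$.

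There is a similar map~$f_0$ to~$\HH^3$ at the place~$v_0$. It is obtained by moving each triangle into a fixed compact set, using a base point and geodesic legs, and applying the rotations~$R_\theta$ along the cylinders. It is uniformly Lipschitz and canonical up to a bounded error.

By reduction theory, $\HH^3\times Z$ contains an invariant family of widely separated horoballs with cocompact complement. The \emph{depth} of a point is its Busemann distance to the boundary if it lies in a horoball, and~$0$ otherwise. We say that a surface has \emph{size}~$(L,D)$ if it admits an $L$-Lipschitz map~$f$ such that~$(f_0,f)$ has depth at most~$D$. We always take~$L$, $D\ge2$.

\begin{Lemma}\label{PushLemma}
A surface of size~$(L,D)$ also has size~$(CLD,C)$.
\end{Lemma}

\begin{proof}
Triangulate the complex with mesh~$1/L$. Cover it by open sets~$V_0$, $V_1$, $V_2$, where~$V_j$ is a union of slightly shrunken stars of the barycentres of the $j$-cells. Let~$\chi_j$ be a subordinate partition of unity. Choose three tree factors of~$Z$. Change the $j$-th tree component of~$f$ by a bounded amount so that it is constant on each component of~$V_j$.

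The image of such a component meets at most one horoball. There is a ray in the $j$-th tree along which the Busemann function of this horoball decreases at a fixed rate. Move along this ray so that the depth decreases by~$\chi_j$ times its value. After all three moves the depth is zero.
\end{proof}

\begin{Lemma}\label{HalfLemma}
Let~$\Sigma$ in Lemma~\ref{FillLemma} be arithmetic of size~$(L,D)$. Then the new vertices can be moved into~$\Lambda$, changing lengths and widths by at most a prescribed power of~$1/W$. The new hole is arithmetic of size
$$\bigl(\tfrac23L+P,\;D+C\log W\bigr)\;,\qquad\text{where }P=C(D+\log W)^2\;.$$
\end{Lemma}

\begin{proof}
If the new vertices are moved a little and the twists are kept, then the widths still add up, because they add up modulo~$z$ and vary continuously. It suffices to move them by at most~$W^{-C}$, measured after the tetrahedra have been brought close to the standard quadruple.

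A twist is realized by a family of length~$2$ that turns the loop formed by the two legs once around itself. Add the bounded number of turns that Lemma~\ref{FillLemma} requires to each cylinder. Distribute the vertices of the chain along the cylinder in steps of at most~$1/100$. By Lemma~\ref{CountLemma} we can choose each new vertex~$h\in\Lambda$ with the required accuracy and with~$d(p,hq)\le C(D+\log W)$, where~$(p,q)$ belongs to its position on the cylinder. Pushing a geodesic outwards as in Lemma~\ref{PushLemma}, we get a leg for~$h$ of depth at most~$D+C\log W$ and length at most~$P/100$. We may assume that~$L\ge P$. At neighbouring positions we prolong this leg by the tracks of~$p$ and~$q$, so that its length is at most~$L/20$. The chains at the spokes of a control are treated in the same way. They have at least~$m_0$ steps for a family of length at most~$3$.

In each new triangle~$(g,h,h')$, where~$g$ is old or a control, move~$p$ to the midpoint of the leg of~$g$. Now all three legs have length at most~$\frac35L$. Across a spoke we join the new data through these midpoints. Across a rim we move~$p$ back along the leg of one old vertex and forward along the leg of the other. We obtain $O(L)$-Lipschitz families of $\frac23L$-Lipschitz legs. On the new cylinders, which have length about~$W/1000$, they become $\frac23L$-Lipschitz. The image of the new map lies in the image of the old one and the new legs, and~$f_0$ has moved by~$O(\log W)$. This bounds the depth.
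\end{proof}

Next we construct \emph{caps}, which cut a hole into bounded parts.

\begin{Lemma}\label{CapLemma}
Let~$\Lambda'\subset SL(2,\OO_S)$ be a congruence subgroup, let~$(1,\gamma)$ be an edge in~$\Lambda'$, and prescribe a foot. Then finitely many triangles in~$\Lambda'$ can be glued by elements of~$\Lambda'\times\Lambda'$ to an oriented surface with~$k\ge1$ free sides. These are equally oriented copies of~$(1,\gamma)$ whose feet are as close to the given one as we like. Each inner edge has~$z=W_0+O(1)$, and~$\Re w=W_0/2+O(1)$ on both sides.
\end{Lemma}

\begin{proof}
Fix four finite places in~$S$. Call an edge~$(g,h)$ in~$\Lambda'$ \emph{special} if~$|z-W_0|<1$ and~$\Im z>0$, and if~$\<g,h\>$ is so large at these places that~$g^{-1}h$ is split there. A triple with nondegenerate Gram matrix has a common special neighbour. Indeed, one can prescribe the three inner products over~$\C$ and then use strong approximation.

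Let~$V$ be the $\Q$-vector space generated by the special edges~$[g,h]$, modulo left translation, antisymmetry and boundaries of special triangles. We claim that~$V=0$. For a nondegenerate pair put~$c(g,g')=[g,h]+[h,g']$, where~$h$ is a common special neighbour. The admissible~$h\in G_0$ for which~$(g,g',h)$ is nondegenerate form a connected open set. If~$h$ and~$h'$ are close to one of its points, then~$g$, $g'$, $h$, $h'$ have a common special neighbour, so~$h$ and~$h'$ give the same value. Thus~$c$ is well-defined. Using common neighbours again, we see that~$c$ is a cocycle on generic triples, and that~$c(g,h)=[g,h]$ for special edges. So~$g\mapsto c(1,g)$ is additive on generic pairs, and it extends to a homomorphism~$\Lambda'\to V$. It vanishes because~$\Lambda'$ has finite abelianization, see~\cite{Se}. This proves the claim.

Choose a triangle~$(1,\gamma,h)$ with the desired foot and two special sides. By the claim, the special sides of~$k$ copies of it can be glued to a finite collection of special triangles.

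It remains to adjust the widths. At a special edge, the~$\theta$ with~$R_\theta\in\Lambda'\times\Lambda'$ form a group of rank at least~$4$ by the unit theorem, and all~$e^{i\theta}$ are algebraic. Suppose that the numbers~$\Re(\theta/l)$ are not dense in~$\R$. Then there are real numbers~$r_1$, $r_2$, $r_3$, linearly independent over~$\Q$, such that all~$e^{r_jl}$ are algebraic. The conjugates~$e^{r_j\bar l}$ are algebraic too. But~$l$ and~$\bar l$ are linearly independent over~$\Q$, so this contradicts the six exponentials theorem~\cite[Chapter~II]{La}. Hence each gluing can be changed by a suitable rotation.
\end{proof}

Let~$\Sigma$ be arithmetic with~$\Re w\ge\frac34W_0$. Choose a cap with its foot in the middle of each wedge, with a common value of~$k$. Insert each cap into the~$k$ copies of its edge in~$k\Sigma$. This tiles~$k\Sigma$ by wide arithmetic holes. Each of them consists of at most~$k$ copies of one triangle of~$\Sigma$ and of parts of one side of each of the three adjacent caps.

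\begin{Proposition}\label{FiniteProp}
There is a finite set~$\F$ of connected wide arithmetic surfaces with the following property. If~$\Sigma$ is wide and arithmetic of size~$(L,L)$, then~$\Sigma\tiles\Sigma'$ for a combination~$\Sigma'$ of members of~$\F$. The number of holes and tetrahedra is at most~$L^C\sum\Re w$, where the sum is over the edges of~$\Sigma$.
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{PushLemma}, and then apply Lemma~\ref{HalfLemma} $O(\log L)$ times with~$W=W_0$. This replaces~$L$ by~$C(\log L)^2$ and multiplies the number of triangles by at most~$L^C$, apart from the factor~$\Re w$ in the first step. We repeat this until~$L$ is bounded. Because~$\Lambda$ is discrete in~$G$, only finitely many wedges occur now up to~$\Gamma$. Fix a cap for each of them and insert the caps.
\end{proof}

\section{Random Pieces}\label{RandomSect}
Let~$N$ be large, and put~$Q_j=\exp\bigl((\log N)^{jA}\bigr)$ for~$j=1,\dots,5$ and a constant~$A\ge2$. An error is \emph{negligible} if it is~$O(N^{-10})$. The word \emph{essentially} means up to a negligible error, in total variation for laws and as a relative error for densities.

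A \emph{window} is a set~$B\times B_f\subset G$ of the following kind. The set~$B$ is semialgebraic of bounded complexity, with norms at most~$Q_3^C$ and volume at least~$Q_3^{-C}$. The set~$B_f$ is a union of double cosets~$UgU$ of level at most~$Q_3^C$ with~$Q_5^{1/3}\le\|g\|\le Q_5^C$.

A \emph{free sample} is a random tuple~$\gv$ in~$\Lambda$, up to~$\Gamma$, that is obtained as follows. Choose a \emph{frame}~$s\in\Gamma\backslash\GG$ by Haar measure. Then choose the~$g_i$ successively and uniformly in~$\Lambda\cap sW_i$. The window~$W_i$ may depend on the previous~$s^{-1}g_j$ and on random parameters that are independent of~$s$. In a \emph{tied sample}, one vertex is a fixed element of~$\Lambda$ of norm at most~$Q_1$, and~$s$ ranges over its stabilizer. If we choose the~$s^{-1}g_i$ uniformly in~$W_i$ instead, we get a density~$\mu$. Its image on Gram matrices is the \emph{Gram density} of the sample. At each place, we require that the Gram determinant on the support of~$\mu$ satisfies
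\begin{equation}\label{TameEq}
|D|\ge Q_3^{-C}\prod\|g_i\|^2\;.
\end{equation}
We discard frames of height greater than~$Q_4$, which have negligible measure.

For the edges of samples, $g_2g_1^{-1}$ will always have eigenvalues of different absolute values in each~$K_v$. A \emph{marker} is an element~$a\in PGL(2,K_S)$ that diagonalizes~$g_2g_1^{-1}$, with the larger eigenvalue first. We mark a sample of two vertices by any rule such that the marker has norm at most~$Q_3^C$ in the frame~$s$. This is possible by~\eqref{TameEq}.

A \emph{box} is a product of discs in the~$K_v$ whose relative radii are large fixed negative powers of~$Q_1$, or lie between two such powers. An edge has \emph{type}~$\nu$ if~$\nu$ is a mixture of uniform probability densities on boxes, and the density of~$x=\<g_1,g_2\>\in K_S$ is essentially bounded by~$\nu$. By convolution we may pass to smaller boxes.

\begin{Lemma}\label{SampleLemma}
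\begin{enumerate}
\item Consider two samples of three or four vertices that are both free or both tied. Assume that their Gram densities essentially agree, and that corresponding vertices have the same norms in their frames up to factors~$Q_3^C$. Then they have essentially the same law.
\item Marked samples of two vertices of the same type have essentially the same law.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma~\ref{CountLemma}, the probability of~$\gv$ for a given frame is essentially~$\mu(s^{-1}\gv)$. Without the bound on the height, unfolding gives the orbit of~$\gv$ the weight~$\int\mu(s^{-1}\gv)\,ds$, where the integral is over~$\GG$ or the stabilizer. This weight is the Gram density multiplied by a universal function of the Gram matrix. For quadruples we include the signs of the determinant among the Gram data.

In~(1), a rotation that maps a tuple in one of the two supports to another such tuple has norm at most~$Q_3^C$ by~\eqref{TameEq}. So the bound on the height is irrelevant for the orbits that have a frame of height at most~$Q_4^{1/2}$. These carry essentially all the mass of both samples.

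In~(2), the group~$\GG$ acts simply transitively on the marked edges with given~$x$. So the unfolded measure on marked edges depends only on the density of~$x$, and linearly so. It is the same for free and tied samples, because the sum over~$g_1\in\Lambda$ unfolds the second factor of~$(\Lambda\backslash G)^2$. Take this measure for the density~$\nu$ and restrict it to markers of height at most~$Q_4^{1/2}$. It essentially dominates both laws. Its mass is essentially~$1$, as one sees from a tied sample whose windows are given by the boxes and by small neighbourhoods of two fixed eigenlines. This proves~(2).
\end{proof}

For a triangle with a marked side, let~$b$ and~$c$ be the off-diagonal entries of~$a^{-1}g_3g_1^{-1}a$, and put
$$y(g_3)=\bigl(\tfrac12\log|b/c|_v\bigr)_{v\ne v_0}\in\R^d\;,\qquad d=|S|-1\;.$$
The diagonal entries and the product~$bc$ are determined by the Gram matrix. The \emph{shear} of a wedge is~$y(g_4)-y(g_3)$. It is additive along paths and is not changed by taking mirrors. With a universal choice of signs, its components are
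\begin{equation}\label{ShearEq}
\begin{gathered}
\frac12\log\left|\frac{E+\sqrt{x_{12}^2-1}\,\sqrt D}{E-\sqrt{x_{12}^2-1}\,\sqrt D}\right|_v\;,\qquad\text{where }x_{ij}=\<g_i,g_j\>\text{ and}\\
E=(1-x_{12}^2)\,x_{34}-x_{13}x_{14}-x_{23}x_{24}+x_{12}(x_{13}x_{24}+x_{14}x_{23})\;.
\end{gathered}
\end{equation}
Here~$\sqrt D$ is the normalized determinant of the quadruple. The product of numerator and denominator is~$D_{123}D_{124}$. The twist that adds~$2i$ to the width adds a vector~$n(x)$ to the shear. Its components are~$\pm2\log|\lambda_v|_v$, where~$\lambda_v$ is the larger eigenvalue of~$g_2g_1^{-1}$.

A \emph{piece} is a tetrahedron in~$\Lambda$, or an iterated filling in~$\Lambda$ of an arithmetic surface with the last hole removed. Its \emph{outer} triangles are those that are not identified with anything. At each outer edge, the adjacent tetrahedra combine to a wedge.

\begin{Definition}
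A random piece is \emph{uniform} if the following holds.
\begin{enumerate}
\item Its combinatorial type is fixed. At each outer edge, the circumference, the width, the shear and~$n(x)$ are essentially constant. The width is bounded, and the other two vectors are at most~$\pl$.
\item Each outer triangle is essentially a sample.
\item Each side of an outer triangle is essentially a sample of some type. In its frame the triangle has norm at most~$Q_5^C$, and its foot is essentially determined by the random parameters.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{RandomProp}
Let~$\Sigma$ be wide and arithmetic. If~$A$ and then~$N$ are large, there is a uniform piece that fills~$\Sigma$. It has at most~$N^{4/5}$ outer triangles. Its outer edges have~$z=N+O(N^{3/4})$, with~$|x|_v\ge Q_5^{3/4}$ at finite places and~$|x|_v\ge Q_1$ at infinite places~$v\ne v_0$.
\end{Proposition}

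\begin{proof}
We first build a model at~$v_0$. Apply Lemma~\ref{HalfLemma} with~$W=W_0$, $W_0^2$, $W_0^4$, \dots\ until~$W\ge(\log N)^2$. The number of triangles and the size stay below~$\pl$. Put~$n=\lfloor N^{3/4}\rfloor$. Define~$W\approx n$ by~$W=nt$, where~$t$ is the width~\eqref{WidthEq} for~$l_{12}=2\pi/W$ and all other lengths~$2\pi/N$. Apply Lemma~\ref{HalfLemma} once more with this~$W$, and call the resulting hole~$\Sigma_1$.

Now take a plain filling of~$\Sigma_1$ with~$n$ tetrahedra at each edge and new lengths~$2\pi/N$. The widths add up without twists, with errors~$O(W^{-2})$. We remove these errors by changing the squared lengths of all rims by~$O(W^{-3})$. This changes their circumferences by~$O(N^{3/4})$. There are at most~$W^{21/20}\pl\le N^{4/5}$ outer triangles.

We keep the vertices of~$\Sigma_1$ that are old or controls, and we call them \emph{fixed}. All other vertices will be random. Choose representatives of the vertices, and choose~$A$ so that the fixed vertices, the model positions and the elements of~$\Gamma$ that relate neighbouring representatives have norm at most~$Q_1$.

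For each edge of~$\Sigma_1$ we form a \emph{free region}. It consists of the random ends of the edge and the vertices of its chain. If the edge has a fixed end~$g$, then the vertices of the chain also form a region \emph{tied} to~$g$. A region meets fewer than~$100$ others. So we can assign finite places of~$S$ to the regions such that intersecting regions get different places. We note three facts.
\begin{itemize}
\item If an outer triangle has a fixed vertex~$g$, then its other vertices lie in a region tied to~$g$. Every tied region that contains one of them is tied to the same~$g$.
\item Every outer triangle or edge without a fixed vertex lies in a free region.
\item If two vertices of an outer triangle lie in a common region, then they have the same relative position in both, because the last filling has no twists.
\end{itemize}

Write~$\epsilon(T)$ for the diagonal matrix with entries~$T$, $T^{-1}$. At a place~$v\ne v_0$ we give a random vertex the form
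$$h=a\,u\,\epsilon(\sigma T)\,u'\,b^{-1}\;.$$
Here~$|T|\asymp Q_5$ if~$v$ is finite, and~$|T|$ is a large power of~$Q_1$ otherwise. We put~$a=b=1$ unless~$h$ lies in a region with place~$v$. In that case we put, in the position of the region,
$$a=u_1\epsilon(T_3)\;,\quad b=u_2\epsilon(T_3)\quad\text{if it is free,}\qquad b=u_1\epsilon(T_2)\;,\quad a=gb\quad\text{if it is tied to }g\;.$$
Here~$|T_j|\asymp Q_j$, and~$u_1$, $u_2$ belong to the region. At~$v_0$ we put~$h=h_0\,u\,\epsilon(\sigma)\,u'$, where~$h_0$ is the model position.

The parameters~$\sigma$, $u$, $u'$, $u_1$, $u_2$ are independent and uniform in neighbourhoods of radius~$\rho$, a large negative power of~$Q_1$. At finite places the matrices range over cosets of a principal congruence subgroup. The centre for~$\sigma$ is~$1$. At~$v_0$, the centres for~$u$ and~$u'$ are inverse to each other. If we let only the~$u'$ and the finite components of~$u$ vary, then~$h$ is uniform in a window. We choose the other parameters first, and then a uniform point of~$\Lambda$ in this window.

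We now choose the remaining centres. Each outer edge has an end that was added in the last filling. Let~$\sigma$ be its parameter. Consider the functions~$x$ and~$\partial x/\partial\sigma$ of the outer edges, the Gram determinants of the outer edges and triangles, and the functions~$E$ and~$\sqrt D$ of the outer wedges. At~$v\ne v_0$ and for~$\sigma=1$, they are Laurent polynomials of bounded degree in~$T$, $T_3$, $T_2$. Their coefficients are polynomials of bounded degree in the matrix parameters, defined over~$K$ and of height at most~$Q_1^C$. Only~$E$ and~$\sqrt D$ could vanish identically. The inner products and Gram determinants have the highest possible degree in~$T$, because the leading terms of the random vertices are independent generic matrices of rank one.

Order the monomials lexicographically. Choose centres in~$SL(2,\Z)$ of norm at most~$N^C$ at which no leading coefficient vanishes. By Liouville's inequality, these coefficients are then at least~$Q_1^{-C}$. So if~$\rho$ is small and~$T$ is large, all our functions are constant up to relative errors~$O(1/Q_1)$. This gives~\eqref{TameEq} and the bounds on~$|x|_v$. It also shows that the larger of the two terms in~\eqref{ShearEq} and their product are essentially constant, and hence so is the shear. At~$v_0$ we choose the centres so that~$|\partial x/\partial\sigma|\ge Q_1^{-C}$. This is possible since~$g_1^{-1}g_2$ has distance at least~$Q_1^{-C}$ from~$\pm1$, and each~$\sigma$ is used for at most six edges. If all other parameters are fixed, then the density of~$x$ as a function of~$\sigma$ is essentially bounded by the uniform density on a box. So each edge has a type.

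It remains to find the frames. Consider an outer triangle or edge with a fixed vertex~$g$, and let~$v$ be the place of its tied region. Define a random element~$s=(gbg^{-1},b)$ as follows. At~$v$, the element~$b$ is the matrix of the region multiplied on the right by a uniform element of a small congruence subgroup. At the other finite places it is uniform in a congruence subgroup of level~$Q_1^C$. At infinite places it is uniform in a ball of radius~$Q_1^{-C}$, much smaller than the windows. By the three facts above, the joint law of the windows is invariant under these subgroups, and the law of the windows at~$v$ in the frame~$s$ is independent of~$s$. The infinite components move the windows negligibly. By Lemma~\ref{CountLemma}, the law of~$\Lambda b$ is essentially Haar measure, since~$Q_2$ exceeds every power of~$Q_1$. By~\eqref{SpinEq} we essentially have a tied sample.

For a triangle or edge in a free region we argue in the same way with the two independent matrices~$a$ and~$b$ of the region. At the other finite places we now use level~$Q_2^C$. This preserves the windows of vertices in tied regions, and it is allowed because~$Q_3$ exceeds every power of~$Q_2$.
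\end{proof}

Our second kind of piece is a single tetrahedron with
\begin{equation}\label{TetEq}
x_{12}\approx x_{34}\approx x\qquad\text{and}\qquad x_{13}\approx x_{14}\approx x_{23}\approx x_{24}\approx x'\;.
\end{equation}
At each place we allow one of two shapes. In the \emph{long} shape, $|x|_v$ is bounded below as in Proposition~\ref{RandomProp} up to a constant. It is at most~$Q_5^C$ at finite places and at most~$Q_1^C$ at infinite places. Moreover, $x'=\kappa x$ for a small nonzero constant~$\kappa\in K_v$. In the \emph{short} shape, the place is complex, and~$x$ and~$x'$ belong to edges with~$|z|\asymp N$. We always use the short shape at~$v_0$.

\begin{Lemma}\label{TetLemma}
Let~$\nu$ and~$\nu'$ be types supported within relative distance~$O(1/Q_1)$ of~$x$ and~$x'$. For any signs of~$\sqrt D$ at the places~$v\ne v_0$, there is a uniform tetrahedron with edges of these types as in~\eqref{TetEq}. The laws of its triangles are essentially independent of the signs and of the orientation. At a place of long shape, the two edges of type~$\nu$ together have essentially a fixed nonzero shear, multiplied by the sign. The other four edges together have essentially the opposite shear.
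\end{Lemma}

\begin{proof}
We have~$D=(1-x)^2((1+x)^2-4x'^2)$ for the central Gram matrix. In the long shape this is a square, and an edge spans a hyperbolic plane. So the Gram matrix is realized with either sign. Choose six boxes independently according to~$\nu$ and~$\nu'$. At a finite place, divide their centres by a square of about the size of~$x$. The resulting matrices lie in a compact set of nondegenerate matrices. So they are realized by model vertices of norm~$\asymp|x|^{1/2}$. At infinite places there are model vertices of norm at most~$Q_1^C$. Condition~\eqref{TameEq} holds for the quadruple and for its triangles and edges.

Take neighbourhoods of the model vertices whose radii are negative powers of~$Q_1$, each much larger than the one before, and all much larger than the boxes. At finite places these are double cosets. Let~$W_i$ be the part of the $i$-th neighbourhood where the inner products with the previous vertices lie in their boxes. This defines a free sample whose Gram density is essentially the product of the six types. We can do the same for any order of the vertices, and by Lemma~\ref{SampleLemma} the law is essentially the same. So we may let any triangle or side come first. This proves uniformity and the claim about the triangles.

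In the long shape, \eqref{ShearEq} gives the shears
$$\frac12\log\left|\frac{2\kappa^2-1+r}{2\kappa^2-1-r}\right|=-\log\left|\frac{1+r}{1-r}\right|\qquad\text{and}\qquad\frac12\log\left|\frac{1+r}{1-r}\right|$$
for the two types, up to~$O(1/Q_1)$. Here~$r=\pm\sqrt{1-4\kappa^2}$.
\end{proof}

\section{Closing Up}\label{CloseSect}
A \emph{stack} of even height~$h$ consists of uniform pieces at the levels~$1,\dots,h$. Their outer triangles form copies of one triangulated surface with alternating orientations. Corresponding triangles must have essentially the same law, and corresponding edges the same type. The width and shear of an edge of the stack are the sums over all levels. By Lemma~\ref{SampleLemma}, the piece of Proposition~\ref{RandomProp} and its mirror can be stacked alternately. The tetrahedra of Lemma~\ref{TetLemma} can be stacked with arbitrary signs.

\begin{Lemma}\label{GlueLemma}
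Consider stacks of heights~$O(N)$ with at most~$e\le N$ edges altogether. Divide these edges into classes of at most six edges of equal type with~$|z|\asymp N$. Assume that each edge has width of real part at most~$\frac23\Re z$. Assume that the total width~$w$ and the total shear~$T$ of each class satisfy
\begin{equation}\label{BalanceEq}
|\Re(z-w)-100W_0|\le10\qquad\text{and}\qquad\bigl|T+\tfrac12\Im(z-w)\,n(x)\bigr|\le\pl\;.
\end{equation}
Then for some~$n$, we can complete~$n$ instances of each piece to a tiling by adding at most~$ne\pl$ tetrahedra and holes from~$\F$.
\end{Lemma}

\begin{proof}
Colour the triangles of each stack by~$c\in\{0,1,2,3\}$ so that neighbours have different colours. We plan to glue a triangle of colour~$c$ at level~$j$ to the same triangle at level~$h+2c+1-j$, whenever this level exists. Each triangle stays free on at most six levels. The product of two different reflections of~$\Z$ is a translation. So the copies of an edge line up in at most six \emph{arcs} and form no cycles.

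Put the arcs of each class in a row. We plan to link each arc to the next one by the edge of a hole of width about~$W_0$. For this we mark the last side of one arc and the first side of the next, so that equal markers give a wedge of this width. By Lemma~\ref{SampleLemma}, the two marked edges have essentially the same law. So the two pieces can be coupled in such a way that, except with negligible probability, they admit such a wedge with shear at most~$\pl$.

Each piece takes finitely many values. For large~$n$, choose~$n$ instances of each piece with nearly the correct frequencies. For each planned gluing and each link, choose a matching between the instances that nearly realizes the coupling. Only a negligible proportion of each matching fails, and there we leave the triangles or arcs unattached.

If all gluings and links of a row succeed, we close it to a cycle by one more edge of a hole. By~\eqref{BalanceEq}, its width has real part between~$W_0$ and~$101W_0$. We make its imaginary part bounded by~$k=-\frac12\Im(z-w)+O(1)$ twists. Its shear is then~$-T+kn(x)+O(\pl)$, which is at most~$\pl$. Each of the remaining arcs is closed separately by one edge with~$\Re w\asymp N$. The number of these exceptional edges is~$O(nN^{-5})$. We now have a tiling whose holes are wide and arithmetic, with~$\sum\Re w=O(ne)$.

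The triangles of the pieces have representatives of norm at most~$\exp\pl$. The same holds for the wedges of the pieces and for the links and closing wedges, because a wedge is bounded in terms of the Gram matrices of its triangles and its shear. For these we use geodesic legs and geodesic families in~$Z$. For an exceptional edge we follow the families of its arc backwards and add~$O(N)$ turns. Its cylinder has length~$\asymp N$, and~$f_0$ moves by~$O(\log N)$. So the holes have size~$(\pl,\pl)$, and Proposition~\ref{FiniteProp} completes the proof.
\end{proof}

Let~$|\Sigma|$ denote the sum of the coefficients of a combination of members of~$\F$.

\begin{Proposition}\label{AlmostProp}
If~$\Sigma$ is wide and arithmetic, then~$\Sigma+\Sigma^*\tiles\Sigma'$ for combinations~$\Sigma'$ of members of~$\F$ with arbitrarily small~$|\Sigma'|$.
\end{Proposition}

\begin{proof}
Stack the piece of Proposition~\ref{RandomProp} and its mirror to the height~$2m$, where~$m=\lfloor N^{9/10}\rfloor$. Consider one edge of this stack, with data~$x_0$, $z_0$, width~$w$ and shear~$T$. Then~$w=O(m)$, and the defect
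$$T_0=T+\tfrac12\Im(z_0-w)\,n(x_0)$$
is at most~$m\pl$. We remove it with~$d+1$ stacks of tetrahedra of a common even height~$h$, chosen so that~$\Re(z_0-w)-2h$ is within~$5$ of~$100W_0$.

At the places~$v\ne v_0$ put~$x_j=\kappa_jx_{j-1}$ for~$j=1,\dots,d+1$. Choose the small constants~$\kappa_j$ so that the vectors~$(\log|\kappa_j|_v)_v$ for~$j\ge2$ form a basis of~$\R^d$. The differences~$n(x_j)-n(x_{j-1})$ for~$j\ge2$ are then essentially a fixed basis. So there are real numbers~$k_j$ of size at most~$m\pl$ such that the vectors
$$T_j=T_0+\sum_{i=1}^jk_i\,n(x_i)$$
end with~$T_{d+1}=0$. At~$v_0$ define~$x_j$ by the circumference~$z_j=6h+100W_0+2ik_j$, with~$4h$ in place of~$6h$ for~$j=d+1$. Give~$x_j$ the type of a single box for~$j\ge1$.

The $j$-th stack consists of the tetrahedra of Lemma~\ref{TetLemma} with~$x=x_{j-1}$ and~$x'=x_j$, of long shape away from~$v_0$. Because~$|T_{j-1}|=o(h)$, we can choose the signs at its levels so that its two edges of type~$x_{j-1}$ have total shear~$-T_{j-1}+O(1)$. The other four then have total shear~$T_{j-1}+O(1)$. The total widths are~$2h+o(1)$ and~$4h+o(1)$. For each~$j$ we put the edges of type~$x_j$ into one class. All these classes satisfy~\eqref{BalanceEq}.

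We do this for every edge and apply Lemma~\ref{GlueLemma}. We obtain a tiling of~$nm(\Sigma+\Sigma^*)$ with at most~$nN^{4/5}\pl$ holes. Now let~$N$ tend to infinity.
\end{proof}

\begin{Theorem}\label{CloseThm}
Let~$\Sigma$ be a combination of members of~$\F$ with~$0\tiles\Sigma$. Then there is a combination~$\Theta$ with~$0\tiles\Theta$ and~$\Sigma+\Theta\tiles0$. Both tilings use~$O(|\Sigma|)$ solid tiles.
\end{Theorem}

\begin{proof}
The combinations~$\Sigma$ with~$0\tiles\Sigma$ span a subspace of~$\Q^\F$. Choose a basis~$\Sigma_1,\dots,\Sigma_r$ among them, and let~$\Sigma_0$ be its sum. Since~$0\tiles\Sigma_0^*$, Proposition~\ref{AlmostProp} gives~$\Sigma_0\tiles\Sigma'$ with~$|\Sigma'|$ as small as we like. Then~$0\tiles\Sigma'$, so~$\Sigma'=\sum c_i\Sigma_i$, and we may assume that~$|c_i|\le\frac12$. Lemma~\ref{CancelLemma} now gives
$$\sum(1-c_i)\,\Sigma_i\tiles0\;.$$
For~$\Sigma=\sum y_i\Sigma_i$ put~$y=2\max|y_i|$ and~$\Theta=\sum\bigl(y(1-c_i)-y_i\bigr)\Sigma_i$.
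\end{proof}

\section{Lattices and Bloch Invariants}\label{MainSect}

\begin{Theorem}\label{LatticeThm}
A torsion free geometrically finite subgroup~$\Delta\subset PSL(2,\C)$ is contained in a lattice if and only if it is conjugate into~$PSL(2,\Qbar)$. In this case the lattice can be chosen torsion free. It can be chosen cocompact if~$\Delta$ has no parabolic elements.
\end{Theorem}

\begin{proof}
Necessity is a classical consequence of local rigidity, see~\cite[Chapter~3]{MR}. Let~$\Delta$ be algebraic and not a lattice. We first enlarge it by the Klein-Maskit combination theorems~\cite{Ma}. A free product with algebraic loxodromic elements makes it non-elementary. At each cusp of rank one we adjoin a long algebraic translation in a transverse direction. Then the quotient~$\Omega/\Delta$ of the domain of discontinuity is a finite union of closed surfaces of genus at least~$2$.

Next we build a geodesic tile. Choose a holomorphic $1$-form on each component, and perturb its absolute and relative periods into~$\Q(\sqrt{-3})$. This gives arbitrarily close Riemann surfaces with equilateral triangulations whose valence is bounded in terms of the genus. By Bowers and Stephenson~\cite{BS}, the surfaces that carry the circle packings of the hexagonal refinements converge to the equilateral surface in the Teichm\"uller metric. So there are circle packings of bounded valence and arbitrarily small mesh on surfaces that admit quasiconformal maps to~$\Omega/\Delta$ with dilatation arbitrarily close to~$1$.

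By the ring lemma~\cite{RS}, the local patterns of these packings form a compact family. At the scale of a circle, the maps are uniformly close to similarities. Shrink the circles slightly, and transport each of them by the images of three equally spaced points. We obtain an invariant triangulation of~$\Omega$ with pairwise disjoint small discs at its vertices. Locally, the pattern is as close to a packing as we like.

For each triangle, take the small disc orthogonal to its three discs. In a packing, the discs of both kinds form a right angled pattern with four of them meeting at each point of tangency. In our pattern, each such point is replaced by a small overlap of the discs of two adjacent triangles. Remove the half spaces over all discs from~$\HH^3$, divide by~$\Delta$, and double along the faces that belong to the vertices. The result is a geodesic tile whose holonomy contains~$\Delta$. Its widths~$t$ are bounded, and its lengths are as small as we like. Together with a hole~$\Sigma$ of widths~$z-t$, it tiles the empty surface. The triangles of~$\Sigma$ are realized by the matrices~$g=\delta\bar\delta^{-1}$ of the discs, on which~$\gamma\in\Delta$ acts by~$g\mapsto\gamma g\bar\gamma^{-1}$. All this is stable under small equivariant changes of the discs.

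We still have to bring the holes into~$\Gamma_0(\mathfrak n)$. Call a triple \emph{reducible} if its three matrices map some line to one and the same line. Fix a coarse simplicial triangulation of~$\Omega/\Delta$ in advance, and label the vertices in~$\Omega$ equivariantly by generic algebraic matrices. For each side of a triangle, choose a line on which its two matrices agree projectively. Some matrix maps these three lines to their three images. Subdivide the triangle by a new vertex with this label. Now all triangles are reducible. By simplicial approximation, we get equivariant labels~$g^0$ on our fine triangulation with the same property.

Choose~$K$ and~$S$ invariant under complex conjugation, so that the lines are defined over~$K$, and so that the labels and the preimage of~$\Delta$ lie in~$SL(2,\OO_S)$. Then choose~$\mathfrak n$ as in Section~\ref{ArithSect}. It is prime to~$\bar{\mathfrak n}$. By strong approximation we can change one disc in each orbit slightly so that
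$$\delta\in SL(2,\OO_S)\;,\qquad\delta\equiv g^0\bmod\mathfrak n\qquad\text{and}\qquad\delta\equiv1\bmod\bar{\mathfrak n}\;.$$
Then~$g\equiv g^0$ modulo~$\mathfrak n$, so each triangle can be moved into~$\Lambda$ by~$SL(2,\OO_S)^2$. At each edge, translated to~$(1,\gamma)$, insert a cap from Lemma~\ref{CapLemma}. We take for~$\Lambda'$ the group generated by~$\gamma$ and the principal congruence subgroup of level~$\mathfrak n$. This group lies in~$\Lambda$ whenever the edge does. So each resulting hole is arithmetic, since it consists of copies of one triangle and of the adjacent caps.

Proposition~\ref{FiniteProp} and Theorem~\ref{CloseThm} now give a tiling of the empty surface by solid tiles that contains our geodesic tile. By Proposition~\ref{GeomProp}, the component that contains it is a hyperbolic manifold of finite volume. Its group contains a conjugate of~$\Delta$, and its cusps come from those of~$\Delta$.
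\end{proof}

We recall some facts about Bloch groups, see~\cite{NY} and~\cite{N2}. The group~$\B(\Qbar)$ is a $\Q$-vector space, and its subspace fixed by~$\operatorname{Gal}(\Qbar/K)$ is~$\B(K)\otimes\Q$. Choose an embedding for each complex place~$v$ of~$K$, and let~$\vol_v$ be the corresponding volume. By Borel's theorem, these volumes identify~$\B(K)\otimes\R$ with~$\R^{r_2}$. The Bloch invariant is the sum of the shapes of any ideal triangulation of degree one, and it lies in~$\B(k(M))\otimes\Q$, where~$k(M)$ is the invariant trace field. By the volume rigidity theorem of Gromov, Thurston and Goldman, a representation of~$\pi_1M$ in~$PSL(2,\C)$ has volume at most~$\vol(M)$, with equality only for the holonomy and its conjugates, see~\cite{Dn}.

\begin{Theorem}\label{BlochThm}
An element~$\xi\in\B(\Qbar)$ has a positive multiple that is the Bloch invariant of a closed connected hyperbolic $3$-manifold if and only if it is dominant.
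\end{Theorem}

\begin{proof}
The number~$\vol(\sigma\beta(M))$ is the volume of a Galois conjugate of the holonomy. It is at most~$\vol(M)$. In the case of equality, $\sigma$ fixes~$k(M)$ and hence~$\beta(M)$. So Bloch invariants are dominant.

Let~$\xi$ be dominant, and let~$K$ be the fixed field of its stabilizer. By Borel's theorem some conjugate of~$\xi$ has positive volume. So~$\vol(\xi)>0$, the field~$K$ is not real, and~$\xi$ lies in the open cone
\begin{equation}\label{ConeEq}
\vol_{v_0}>0\;,\qquad\vol_{v_0}>|\vol_v|\quad\text{for all complex places }v\ne v_0\;.
\end{equation}
The extremal rays of its closure are given by vectors of signs~$(\varepsilon_v)$ with~$\varepsilon_{v_0}=1$. We approximate each of them by Bloch invariants. We use no geodesic tiles. All our tetrahedra lie in~$SL(2,K)$, so the rotations that glue them are defined over~$K$, and all holonomy groups lie in~$PGL(2,K)$.

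Take a single stack of even height~$N$ from Lemma~\ref{TetLemma}. At all complex places we use the short shape with the circumferences~$2N+100W_0$ and~$4N+100W_0$. Relative to the orientation, we use the sign~$\varepsilon_v$ at all levels. Here the angles are essentially real, so the shears are negligible. At the other places we use the long shape with alternating signs, so that the shears cancel. The two classes of edges satisfy~\eqref{BalanceEq}. Lemma~\ref{GlueLemma} gives a tiling of the empty surface with~$nN$ tetrahedra from the stack and at most~$n\pl$ other tiles.

Before closing up, we prepare for connectedness. As in Lemma~\ref{CapLemma}, glue two copies of a special triangle to a closed surface~$Y$ whose two sides are wide arithmetic holes. Fill each hole of our tiling once with~$W=W_0$. Then insert a copy of~$Y$, and join each of its two sides to a triangle of the hole. Two triangles~$(g_1,g_2,g_3)$ and~$(g_4,g_5,g_6)$ are joined by the three tetrahedra on four consecutive vertices, with new circumferences close to~$W_0$. The required position of the second triangle can be approximated by an element of~$\Lambda\times\Lambda$. So the new holes are wide and arithmetic. We do this in one fixed way for each member of~$\F$.

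Now Proposition~\ref{FiniteProp}, Theorem~\ref{CloseThm} and Proposition~\ref{GeomProp} give a closed hyperbolic manifold. It still has at most~$n\pl$ tetrahedra that do not come from the stack. We keep only the components that contain a tetrahedron of the stack. Each of them contains a non-separating copy of the surface formed by the pairs of pants of~$Y$.

At a complex place~$v$, a tetrahedron of the stack is close to the standard quadruple if~$\varepsilon_v=1$. Otherwise it is close to the inverse, which is also the complex conjugate. So its eight simplices contribute~$\varepsilon_vV+o(1)$ to~$\vol_v$, where~$V$ is the volume of the block. Every other tetrahedron contributes a bounded amount. Hence the total Bloch invariant~$\beta$ satisfies
$$\lim_{N\to\infty}\frac{\vol_v(\beta)}{nNV}=\varepsilon_v\;.$$

For large~$N$, the element~$\xi$ therefore lies in the interior of the cone spanned by these invariants. As all these vectors are rational, a positive multiple of~$\xi$ is a sum~$\sum\beta(M_i)$, where each~$M_i$ is connected and contains a non-separating copy of~$Y$. Cut all~$M_i$ along these copies and glue them back cyclically. The result is again a tiling by the same tetrahedra. Its manifold is connected, and its Bloch invariant is~$\sum\beta(M_i)$.
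\end{proof}

\section{Some Consequences}\label{MoreSect}

\begin{Corollary}
An element of~$\Bhat(\C)\cong H_3(SL(2,\C^\delta))$ has a positive multiple that is the fundamental class of a closed connected hyperbolic $3$-manifold if and only if its image in~$\B(\C)$ lies in~$\B(\Qbar)$ and is dominant.
\end{Corollary}

\begin{proof}
The kernel of~$\Bhat(\C)\to\B(\C)$ is~$\Q/\Z$ by~\cite{GZ}. So Theorem~\ref{BlochThm} realizes a multiple of the element up to torsion. The manifold contains a non-separating surface and has cyclic covers of every degree. A suitable one removes the torsion.
\end{proof}

\begin{Corollary}
A closed hyperbolic surface is isometric to an embedded totally geodesic surface in a closed hyperbolic $3$-manifold if and only if its Fuchsian group has algebraic traces. A number~$\ell$ with~$\Re\ell>0$ is the complex length of a simple closed geodesic in a closed hyperbolic $3$-manifold if and only if~$e^\ell$ is algebraic.
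\end{Corollary}

\begin{proof}
A non-elementary group with algebraic traces is conjugate into~$PSL(2,\Qbar)$. Apply Theorem~\ref{LatticeThm} to the Fuchsian group or to the cyclic group. Finitely generated subgroups of cocompact lattices are separable by Agol's theorem~\cite{Ag}. So the surface or the geodesic lifts to an embedding in a finite cover.
\end{proof}

\begin{Remark}
The multiple in Theorem~\ref{BlochThm} cannot be avoided, because~$\B(\Qbar)$ is divisible and hyperbolic volumes are bounded below. We do not determine which multiples occur. Our results also do not decide whether~$\B(\Qbar)=\B(\C)$.
\end{Remark}

\end{document}
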